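\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Av}{\mathop{\mathbb E}}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\meas}{meas}
\title{\textbf{Stars, rectangles and a uniform bound\\ in Waring's problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that $G(k)<5.5k$ for every positive integer $k$. The smallest
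coefficient previously known to hold for all $k$ was $6.873$, and no
coefficient below $4$ is possible. We also obtain explicit bounds for
intermediate powers, such as $G(20)\le103$. The proof adds two arguments
to the factors-and-fibres method of Chow and Dietmann. One treats the
fibres of many power maps in a single Gram matrix. The other uses two
fibres at once, so that the Gram entries occur squared. All numerical
steps can be checked with a pocket calculator.
\end{abstract}
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}
Denote by $G(k)$ the smallest $s$ such that all large integers are sums
of at most $s$ positive $k$th powers, and by $G_1(k)$ the smallest $s$
that serves outside a set of density zero. Bounds of order $k\log k$ go
back to Vinogradov. The sharpest of them, due to Br\"udern and Wooley
\cite{BW}, rests on the smooth numbers of Vaughan \cite{V89} and the
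efficient differencing of Wooley \cite{W92,W95}. Chow and Dietmann
\cite{CD} removed the logarithm. Davidson \cite{D1} then proved
$G(k)<6.873k$ for all $k$. In a sequel \cite[Theorem 1.1]{D2} he lowered
the coefficient to $6.830$ for $k\ge120$, to $6.258$ for $k\ge10^{12}$,
and to $6.216216302$ for all sufficiently large $k$. Our concern is the
coefficient that holds without any restriction on $k$.

\begin{theorem}\label{thm:main}
We have $G(k)<5.5k$ for all $k\ge1$. For $10\le k\le20$ the bounds of
Table~\ref{tab:small} hold.
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{lrrrrrrrrrrr}
\toprule
$k$&10&11&12&13&14&15&16&17&18&19&20\\
\midrule
Earlier&50&57&64&70&77&83&90&97&104&110&117\\
$G(k)\le$&49&54&59&65&70&75&81&86&92&97&103\\
\bottomrule
\end{tabular}
\caption{Intermediate powers. The earlier values are those of
\cite[Theorem 1.2]{D2} for $k=10$ and of \cite[Theorem 1.1]{D1} otherwise.}
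\label{tab:small}
\end{table}

The same mean value gives a bound for almost all integers. The
corresponding coefficient in \cite[Theorem 1.2]{D1} is $3.4365$.

\begin{theorem}\label{thm:density}
If $k\ge9$ is not a power of two, then $G_1(k)<2.75k+1$.
\end{theorem}

Since $G(k)\ge4k$ for $k=4,8,16,\ldots$, the best possible statement of
the shape of Theorem~\ref{thm:main} would be $G(k)\le4k$. We do not reach
it. The theorem closes a little under half of the gap between $6.873$
and $4$.

The method of \cite{CD} counts the frequencies at which a Weyl sum of
length $Y$ saves no more than a factor $Z$. A divisor $m$ is taken out of
the roots. A Gram matrix then shows that a fibre of
$\alpha\mapsto m^k\alpha$ holds at most about $Z^2$ such frequencies,
provided that the entries of the matrix save more than $Z^2$. We keep this
framework and add two arguments.

The first varies the modulus. If fibres typically contain more than one
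large value, then a walk along fibres belonging to different primes
reaches a \emph{star} of large values, and the star is too big for its own
Gram matrix. So fibres are essentially trivial once $Z\le Y^{\zeta}$,
where $\zeta$ has order $k^{-2/3}$. In \cite{D1} the iteration is ended by
a minor-arc exponent of order $1/(k\log k)$.

The second argument concerns a \emph{rectangle} $\cF+\cF'$ of frequencies
whose two sides have coprime denominators. There a saving of little more
than $Z$ in the entries is enough. The large values need not fill a
rectangle. When they do not, the fibres in one direction grow on
projecting out the other, and this can happen only a few times.

Marked primes and the Gram matrix come from \cite{CD}. We follow
\cite{D1} in using an unrestricted cofactor, in starting from Wooley's
mean value, and in the final pruning. Lemma~\ref{lem:diff} is essentially
\cite[Lemma 3.2]{D1}. Lemma~\ref{lem:vino} is an arithmetic version of
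Heath-Brown's derivative test \cite{HB}. Lemma~\ref{lem:gain} is one step
of efficient differencing, and the inequality \eqref{eq:rect} is a simple
relative of the double large sieve \cite{BI}.

\section{Marked roots and their averages}\label{sec:roots}
Write $\e(t)=\exp(2\pi it)$ and $\T=\mathbb R/\Z$, and let $\Av$ denote an
average. Fix $k\ge9$ and a large integer $R$, and let $M\to\infty$.
Implied multiplicative constants may depend on every parameter except
$M$. A term $O(1)$ in an exponent of $M$ does not depend on $R$. We write
$A\lesssim B$ for $|A|\le M^{o(1)}B$.

For $1\le i\le R$ let $\cP_i$ be the set of primes in $(2^{i-1}M,2^iM]$.
We call them the \emph{marked} primes with \emph{label} $i$. For a set $I$
of labels, $\cD_I$ consists of the products of one prime from each
$\cP_i$, $i\in I$. Put $Y_I=2^{R^2}M^{|I|+1}$ and
\begin{equation}\label{eq:F}
 F_I(\alpha)=\Av_{d\in\cD_I}\ \Av_{1\le x\le M}\e(\alpha(dx)^k)
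 =\frac1{Y_I}\sum_{n\le Y_I}c_n\e(\alpha n^k).
\end{equation}
The products $dx$ are distinct, so $0\le c_n\lesssim1$. Also $c_n=0$ if
$n$ has a marked prime factor whose label is outside $I$. For disjoint
sets $I,J$ define
\[
 \Theta_{I,J}(\alpha)=\Av_{d\in\cD_J}|F_I(d^k\alpha)|.
\]
Moving a label from $I$ to $J$ can only increase this function. For
$U\subset J$ we have
\begin{equation}\label{eq:tower}
 \Theta_{I,J}(\alpha)=\Av_{m\in\cD_U}\Theta_{I,J\setminus U}(m^k\alpha).
\end{equation}
The terms here are nonnegative. This will allow us to choose $m$ so that
the averages attached to all divisors of $m$ are large at the same time.

Let $\varrho\ge2$ be even and define $\Delta>0$ by
$\Delta\exp(\Delta)=\exp(1-\varrho/k)$. Wooley \cite[Lemma 2.1]{W95}
showed that for each $\delta>0$ there is $\eta>0$ for which the $\varrho$th
moment of the Weyl sum over the $Y^\eta$-smooth integers up to $Y$ is
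$O(Y^{\varrho-k+k\Delta+\delta})$. By orthogonality,
\begin{equation}\label{eq:wooley}
 \int_\T|F_I(\alpha)|^\varrho\dd\alpha\lesssim Y_I^{-k+k\Delta+\delta}
\end{equation}
as soon as $|I|$ is large in terms of $k,\varrho,\delta$.

\section{Conductor estimates}\label{sec:conductor}
In this section $Y=Y_I$ for some $I$, and $m\le Y^{1/2}$ is a product of
distinct marked primes. Their labels may coincide. The number of these
primes is bounded, and so is the number of divisors of $m^k$. Put
$\Gamma_m=m^{-k}\Z/\Z$ and
\[
 g_m(t)=\frac1Y\sum_{n\le Y,\ (n,m)=1}\e(tn^k)\qquad(t\in\Gamma_m).
\]
The denominator of $t\in\Gamma_m$ is squarefree exactly when $mt=0$.
If $q\mid m^k$ and $1\le v\le k$, then by Hensel's lemma a unit has
$O(1)$ $v$th roots modulo $q$. For $q\mid m^k$ and $q\le Y$,
orthogonality therefore gives
\begin{equation}\label{eq:parseval}
 \sum_{t\in q^{-1}\Z/\Z}\Bigl|\sum_{n\le Y,\ (n,m)=1}b_n\e(tn^k)\Bigr|^2
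 \ll Y\sum_n|b_n|^2.
\end{equation}
Throughout the paper $a_j=2^{j+1}-1$, so that $a_j-1=2a_{j-1}$.

\begin{lemma}\label{lem:diff}
Let $q\mid m^k$ and $2\le v\le k$. Let $\Psi\in\Z[n]$ reduce to a nonzero
multiple of $n^v$ modulo each $p\mid q$. Let $S$ be $Y^{-1}$ times the sum
of $\e(\Psi(n)/q)$ over an interval of length at most $Y$, from which
$O(1)$ classes modulo each $p\mid m$, including the zero class, have been
removed. Then
\begin{equation}\label{eq:complete}
 S\lesssim q^{1/2}/Y+\mu^2(q)q^{-1/2}.
\end{equation}
If $0\le j\le v-2$, $W\ge1$ and $q\le Y^{j+2}W^{-2a_j}$, then
$S\lesssim M/W+\mu^2(q)q^{-1/2}$.
\end{lemma}
\begin{proof}
Inclusion--exclusion at the primes not dividing $q$ leaves $O(1)$
progressions with difference prime to $q$. Complete these sums modulo $q$.
For $p^e\Vert q$ the complete sum with phase $\Psi(n)+bn$ is
$O(p^{e/2})$. For $e=1$ this is Weil's bound. For $e\ge2$ only the roots
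of $\Psi'+b$ modulo $p^{\lfloor e/2\rfloor}$ contribute. There are fewer
than $v$ of them, because $\Psi''$ is a unit at each unit, and for odd $e$
each carries a quadratic Gauss sum. If $e\ge2$ and $b=0$ there are no
such roots. This proves \eqref{eq:complete} and the case $j=0$.

Let $j\ge1$ and use induction. If $W^{2^{j+1}}>Y$, the hypothesis for $j$
implies the one for $j-1$. We may thus assume that $W^4\le Y$ and
$q>Y^2/W^2$. Choose $L$ with $\rad(q)\mid L\mid q$ and
$Y/W^2\le L\ll MY/W^2$. Cauchy's inequality over the classes modulo $L$
gives
\[
 |S|^2\ll\frac LY+\frac LY\sum_{1\le h\le Y/L}|S_h|,
\]
where $S_h$ has phase $(\Psi(n+Lh)-\Psi(n))/q$. The polynomial
$(\Psi(n+Lh)-\Psi(n))/(Lh)$ is congruent to $\Psi'$ modulo $\rad(q)$.
So $S_h$ is a sum of the same kind, with $v-1$ in place of $v$ and with
modulus $q_h=q/(q,Lh)\le Y^{j+1}(W^2)^{-2a_{j-1}}$. The mean of
$q_h^{-1/2}$ over $h$ is $\ll(q/L)^{-1/2}\ll M/W^2$. Hence
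$|S|^2\lesssim M/W^2$.
\end{proof}

\begin{lemma}\label{lem:vino}
Suppose that $T\ge\sqrt{30}$, that $(T-1.7)(T+10)\le k$, and that
$m^k\le Y^{(T-1.7)/(1+T/k)}$. Then $g_m(t)\lesssim MY^{-1/T^2}$ for all
$t\in\Gamma_m$ with $mt\ne0$.
\end{lemma}
\begin{proof}
Let $m=Y^\theta$ and let $q=Y^U$ be the denominator of $t$. Then
$\theta\le1/(T+10)$ and $U+T\theta\le T-1.7$. If $U\le4$, apply
Lemma~\ref{lem:diff} with $j=3$ and $W=Y^{1/30}$. Suppose that $U>4$,
and let $\nu\ge5$ be the least integer with $U+\nu\theta\le\nu-1/\nu$.
The largest integer $\nu_0$ with $\nu_0(\nu_0+1)\le T^2$ exceeds $T-3/2$
and so satisfies this inequality. Thus $\nu(\nu+1)\le T^2$. We claim that
\begin{equation}\label{eq:lower}
 2U\ge\nu+1+\nu(\nu-1)\theta.
\end{equation}
For $\nu=5$ this follows from $U>4$. For $\nu\ge6$ it follows from the
minimality of $\nu$, because
$\nu-3-2/(\nu-1)\ge(\nu-1)(\nu+2)/(\nu+10)$.

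By M\"obius inversion it is enough to bound the sum of $\e(tn^k)$ over
$n\le Y'$, $(n,q)=1$, for $Y'\le Y$ and any $t$ of denominator $q$.
Define $L$ by $v_p(L)=\lceil v_p(q)/(\nu+1)\rceil$, and put
$H=\lfloor Y/L\rfloor$ and $q_i=q/(q,L^i)$. Since $L^{\nu+1}\le qm^\nu$,
the choice of $\nu$ and \eqref{eq:lower} give
\[
 H^{\nu-1}\gg L,\qquad q_{\nu-1}\ge Y.
\]
Write $n=x+Lh$ and average over $1\le h\le H$. Modulo one the phase is a
polynomial of degree at most $\nu$ in $h$. Its coefficients
$\beta_i(x)=t\binom kiL^ix^{k-i}$ have denominators $q_i$. Our sum is at
most $H^{-1}\sum_xf^*(\beta(x))$. Here $|x|\le Y$, $(x,q)=1$, and
$f^*(\beta)$ is the largest modulus of
$\sum\e(\beta_1h+\dots+\beta_\nu h^\nu)$ over subintervals of $[1,H]$.

Cut $\T^\nu$ into boxes with sides $H^{-1},\dots,H^{-\nu}$. We show that
each box contains $\beta(x)$ for only $O(1)$ values of $x$. As
$q_\nu\mid L$, the coordinate $\beta_\nu$ takes $O(1)$ values in the box.
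This confines $x$ to $O(1)$ classes modulo $q_\nu$. On one such class
$\beta_{\nu-1}$ varies by multiples of $1/L$, so it too takes $O(1)$
values. This confines $x$ to $O(1)$ classes modulo $q_{\nu-1}$, as
required.

By partial summation $f^*$ varies by a bounded factor on each box. Put
$2s=\nu(\nu+1)$. Vinogradov's mean value theorem \cite{BDG,W19} and
completion give $\int_{\T^\nu}(f^*)^{2s}\lesssim H^s$. A box has volume
$H^{-s}$, so $\sum_xf^*(\beta(x))^{2s}\lesssim H^{2s}$. By H\"older's
inequality our sum is $\lesssim Y^{1-1/(2s)}$.
\end{proof}

For $y,\sigma>0$ let $\cL(y,\sigma)$ be the largest of the numbers
\[
 (j+2)y-2a_j\sigma\quad\bigl(0\le j\le\min(4,k/2-2)\bigr),
 \qquad \frac{y(T-1.7)}{1+T/k}\quad\bigl(T=\sqrt{y/\sigma}\,\bigr).
\]
The last is admitted only if $T$ meets the two conditions of
Lemma~\ref{lem:vino}. If $Y=X^y$ and $m^k\le X^{\cL(y,\sigma)}$, then
$m\le Y^{1/2}$ automatically, and the two lemmas give
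\begin{equation}\label{eq:pointwise}
 g_m(t)\lesssim MX^{-\sigma}\qquad(t\in\Gamma_m,\ mt\ne0).
\end{equation}
In mean square one can do better on sets that meet few cosets of a
subgroup.

\begin{lemma}\label{lem:gain}
Let $m=m_1m_2$, $1\le j\le4$ and $W\ge1$. Suppose that $m_1^km_2\le Y/W$
and $m_2^{k-1}\le Y^{j+1}W^{-2a_{j-1}}$. If $\cF\subset\Gamma_m$ meets at
most $N$ cosets of $\Gamma_{m_1}$, then
\[
 \sum_{t\in\cF}|g_m(t)|^2\lesssim1+MN/W+|\cF|\,m/Y.
\]
\end{lemma}
\begin{proof}
Consider a coset $t_2+\Gamma_{m_1}$, where $t_2\in\Gamma_{m_2}$ has
denominator $q_2$. Put $L=m_1^km_2$. Summing over the whole coset imposes
the congruence $n^k\equiv n'^k\pmod{m_1^k}$. Cauchy's inequality, over
the $O(m_2)$ classes modulo $L$ with a given $k$th power modulo $m_1^k$,
then gives
\[
 \sum_{t\in t_2+\Gamma_{m_1}}|g_m(t)|^2
 \ll\frac LY+\frac LY\sum_{1\le h\le Y/L}|S_h|.
\]
Here $S_h$ has phase $t_2((n+Lh)^k-n^k)$ and modulus
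$q_h=q_2/(q_2,m_2h)$, which divides $m_2^{k-1}$. Lemma~\ref{lem:diff},
with $j-1$ and $v=k-1$, shows that $S_h\lesssim M/W$ unless $q_h$ is
squarefree. In that case $q_2\mid m_2^2h$. If $q_2\ge m_2^2W$, this
happens for a proportion at most $1/W$ of the $h$, and the coset
contributes $\lesssim M/W$.

All points of the remaining cosets have denominator at most $Ym$. Those
with denominator at most $Y$ contribute $O(1)$ by \eqref{eq:parseval}.
The others have $|g_m(t)|^2\lesssim m/Y$ by \eqref{eq:complete}.
\end{proof}

\section{Fibre estimates and the moment recursion}\label{sec:recursion}
Let $\Theta_{I,J}^{(m)}$ be obtained from $\Theta_{I,J}$ by replacing the
terms with $(d,m)>1$ by zero. For $\cF\subset\Gamma_m$ put
\[
 \cS(\cF)=\max_{(d,m)=1}\ \max_{t_0\in\Gamma_m}\
 \sum_{t\in\cF}|g_m(d^k(t-t_0))|^2.
\]

\begin{lemma}\label{lem:fibre}
Let $Y=Y_I$. Let $m,m'\le Y^{1/2}$ be coprime products of distinct marked
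primes with labels outside $I$. For all $\alpha\in\T$,
$\cF\subset\Gamma_m$ and $\cF'\subset\Gamma_{m'}$,
\begin{align}
 \sum_{t\in\cF}\Theta_{I,J}^{(m)}(\alpha+t)^2
 &\lesssim1+|\cF|\max_{mt\ne0}|g_m(t)|,\label{eq:gram}\\
 \sum_{t\in\cF}\sum_{t'\in\cF'}\Theta_{I,J}^{(mm')}(\alpha+t+t')^2
 &\lesssim\bigl(|\cF|\,\cS(\cF)\bigr)^{1/2}
 \bigl(|\cF'|\,\cS(\cF')\bigr)^{1/2}.\label{eq:rect}
\end{align}
\end{lemma}
\begin{proof}
By Cauchy's inequality it suffices to treat one term $F_I(d^k\cdot)$.
Multiplication by $d^k$ is an automorphism of the groups concerned.

For \eqref{eq:gram}, split the Gram matrix
$(g_m(d^k(t_1-t_2)))_{t_1,t_2\in\cF}$ according to whether $m(t_1-t_2)=0$.
The first part is block diagonal and has norm $O(1)$, by
\eqref{eq:parseval} with $q=m$. The norm of the second is at most $|\cF|$
times its largest entry.

For \eqref{eq:rect} put $A(l)=\sum_{t\in\cF}\e(d^ktl)$, and define $A'$
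from $\cF'$ in the same way. On opening the square in \eqref{eq:F} we
find that the left side is
\[
 \lesssim Y^{-2}\sum_{n,n'\le Y,\ (nn',mm')=1}
 |A(n^k-n'^k)|\,|A'(n^k-n'^k)|.
\]
Now apply Cauchy's inequality and use the identity
\[
 Y^{-2}\sum_{n,n'\le Y,\ (nn',m)=1}|A(n^k-n'^k)|^2
 =\sum_{t_1,t_2\in\cF}|g_m(d^k(t_1-t_2))|^2. \qedhere
\]
\end{proof}

Fix an even $\varrho\ge k+2$, a small $\delta>0$ and a large real number
$z$, and put $Z=M^z$. Let $E(I,J)$ be the least exponent $E$ such that,
for each fixed $c>0$,
\[
 M^{k|I\cup J|}\int_{\Theta_{I,J}\ge c/Z}(Z\Theta_{I,J})^\varrho\dd\alpha
 \lesssim M^E.
\]
Moving a label from $I$ to $J$ does not decrease $E(I,J)$. A \emph{row}
is a triple $(y,D,\lambda)$, with $y\ge2$, of one of three kinds.
\begin{itemize}
\item A \emph{Gram row} is $(y,1/u',0)$, where $0<2u'\le\cL(y,2)$.
\item A \emph{star row} is $(y,0,0)$, where $4k\le\cL(y,2)$.
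\item A \emph{rectangle row} is $(y,1/u,2\kappa(u+1))$, where $k\ge12$
and $\kappa\ge2$ is an integer. We require numbers $u'\in[1,u]$ and
$\sigma$ with
\begin{equation}\label{eq:row}
 2u'\le\cL(y,2),\qquad \frac u{u'}<1+(\kappa-1)(\sigma-1),\qquad
 \frac u{u'}\le\frac{\varrho-1}k.
\end{equation}
We also require that either $2u\le\cL(y,\sigma)$ or, for some
$1\le j\le4$ and $\eta>0$,
\begin{equation}\label{eq:rowgain}
 2u=(j+2)y-a_j\eta,\qquad \frac2k\le\frac{y-\eta}u\le1,\qquad
 2\sigma=\eta+\frac{y-\eta}u-\frac2k.
\end{equation}
\end{itemize}

\begin{proposition}\label{prop:step}
Let $(y,D,\lambda)$ be a row, and let $z$ be large in terms of $k$,
$\delta$ and the row. Suppose that $|I|=\lceil(1+\delta)yz\rceil$ and
$|J|\ge\max(1,(1+\delta)\lambda z/k)$. Then some nonempty $U\subset J$
satisfies
\[
 E(I,J)\le E(I,J\setminus U)+kD|U|.
\]
\end{proposition}

The proof takes up the rest of this section. We omit the subscript $I$
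from $\Theta$. Suppose that the conclusion fails. A dyadic decomposition
then gives $\eps>0$ and a sequence of values of $M$ with the following
property. There is a level $\tau\gg1/Z$ such that the set
$\Omega=\{\tau\le\Theta_J<2\tau\}$ has positive measure and
\begin{equation}\label{eq:excess}
 \int_{\Theta_{J\setminus U}\ge c\tau}
 (\Theta_{J\setminus U}/\tau)^\varrho\dd\alpha
 \le M^{k(1-D)|U|-\eps}\meas\Omega\qquad(\varnothing\ne U\subset J),
\end{equation}
where $c=4^{-R-1}$.

Write $Y=Y_I=X^y$, so that $Z^{1+\delta}\le X\ll MZ^{1+\delta}$. For
fixed $u>0$ and large $z$, a product $m$ of at most $2uz/k+2$ marked
primes satisfies
\begin{equation}\label{eq:size}
 m^k\le M^{-2k}X^{2u}.
\end{equation}
Thus if $2u'\le\cL(y,2)$ and $m$ has at most $2u'z/k+2$ prime factors,
\eqref{eq:pointwise} gives
\begin{equation}\label{eq:entry}
 g_m(t)\lesssim Z^{-2-\delta}\qquad(mt\ne0).
\end{equation}
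If the labels of these primes lie in $J$, then \eqref{eq:gram} shows that
for each $J'\subset J$
\begin{equation}\label{eq:list}
 \text{a coset of $\Gamma_m$ has $\lesssim Z^2$ points at which
 $\Theta^{(m)}_{J'}\gtrsim1/Z$.}
\end{equation}

\subsection{Gram rows and star rows}
Fix $i\in J$ and put $T_p(\alpha)=\Theta_{J\setminus\{i\}}(p^k\alpha)$ for
$p\in\cP_i$. By \eqref{eq:tower} there is $A\ge1/2$ with
\[
 \sum_p\meas\{\alpha\in\Omega:A\tau\le T_p(\alpha)<2A\tau\}
 \gtrsim(M/A)\meas\Omega.
\]
A \emph{line} in direction $p$ is a coset of $\Gamma_p$ on which
$A\tau\le T_p<2A\tau$. A \emph{point} is an element of $\Omega$. Count the
points, lines and incidences in a random coset of the finite group
$\sum_{p\in\cP_i}\Gamma_p$. Let $d_1$ and $d_2$ be the ratios of the mean
number of incidences to the mean numbers of points and of lines. The last
display and \eqref{eq:excess} give
\[
 d_1\gtrsim M/A,\qquad d_2\gtrsim M^{kD+\eps}A^{\varrho-1}.
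\]
In some coset the number of incidences exceeds $d_1/3$ times the number
of points plus $d_2/3$ times the number of lines. In this coset
repeatedly delete points on fewer than $d_1/3$ lines and lines with fewer
than $d_2/3$ points. A nonempty configuration survives. A line has
$\ll M^k$ points and $\varrho-1>k$, so $M/A$ exceeds a fixed positive
power of $M$. At every surviving point, the lines through it show that
$\Theta_J^{(m)}\gtrsim1/Z$ for every product $m$ of boundedly many primes
of $\cP_i$.

Start a random walk at a fixed surviving point $\alpha_0$. At each step
choose uniformly a surviving line through the current point in a
direction not yet used, and then another surviving point on that line.
After $l$ steps we are at $\alpha_0+\sum_pt_p$, with $l$ nonzero
components $t_p\in\Gamma_p$. An endpoint determines its components, so
it comes from at most $l!$ walks.

For a Gram row take $l=\lceil2u'z/k\rceil$. There are
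$\gtrsim M^{l(1+kD+\eps)}$ walks and $\ll M^l$ sets of directions. So for
some product $m$ of $l$ primes the coset $\alpha_0+\Gamma_m$ contains
$\gtrsim M^{l(kD+\eps)}\ge Z^2M^\eps$ endpoints. This contradicts
\eqref{eq:list}.

For a star row take $l=\lfloor2z\rfloor+1$. Let $\alpha',\alpha''$ be the
endpoints of two independent walks, and let $m',m''$ be the products of
their directions. For some $d\in\cD_J$ the mean of
$1_{(d,m')=1}|F_I(d^k\alpha')|$ is $\gtrsim1/Z$. In \eqref{eq:F} we may
insert the condition $(n,m')=1$. Aligning the phases and applying
Cauchy's inequality in $n$, we obtain
\begin{equation}\label{eq:star}
 Z^{-2}\lesssim\Av\,1_{(d,m'm'')=1}
 \bigl|g_{[m',m'']}(d^k(\alpha'-\alpha''))\bigr|
 \lesssim Z^{-2-\delta}+\Av\,\mu^2(q)q^{-1/2},
\end{equation}
where $q$ is the denominator of $\alpha'-\alpha''$. Here we used
\eqref{eq:entry} with $u'=2k$, and \eqref{eq:complete}.

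Fix the first walk, and give each step of the second a weight. The weight
is $1/M$ if its direction $p$ does not divide $m'$. If $p\mid m'$, the
weight is $1$, $M^{-1/2}$ or $0$ according as the two $p$-components are
equal, differ by a fraction with denominator $p$, or neither. The two
walks have equally many unshared directions. Hence $\mu^2(q)q^{-1/2}$ is
at most the product of the weights. Given the earlier steps, the mean
weight of a step is
\[
 \lesssim\frac1M+\frac AM\Bigl(\frac1{d_2}
 +\min\Bigl(1,\frac M{d_2}\Bigr)M^{-1/2}\Bigr)
 \ll\frac1M+\frac A{Md_2^{1/2}}\lesssim\frac1M.
\]
The last mean in \eqref{eq:star} is therefore $\lesssim M^{-l}$. As
$l>2z$, this is a contradiction.

\subsection{Rectangle rows}
\paragraph{Choice of a fibre.}
Choose $(\alpha,m)\in\Omega\times\cD_J$ at random, with density
proportional to $|F_I(m^k\alpha)|$. For $U\subset J$ let $m_U$ be the
product of the primes of $m$ with labels in $U$, and put
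\[
 T_U=\Theta_{J\setminus U}(m_U^k\alpha),\qquad
 N_U=|\Omega\cap(\alpha+\Gamma_{m_U})|.
\]
The pair $(\alpha,m_U)$ has density proportional to $T_U$. By
\eqref{eq:tower}, for $U\subset V$ the event $T_V<cT_U$ has probability at
most $c$. For $U\ne\varnothing$ consider the event that $T_U\ge c\tau$ and
$N_U<M^{kD|U|+\eps/2}(T_U/\tau)^{\varrho-1}$. Substituting
$\beta=m_U^k\alpha$ and using \eqref{eq:excess}, we bound its probability by
\[
 \frac{M^{-k|U|}M^{kD|U|+\eps/2}}{\meas\Omega}
 \int_{\Theta_{J\setminus U}\ge c\tau}
 (\Theta_{J\setminus U}/\tau)^\varrho\dd\beta\le M^{-\eps/2}.
\]
So with probability at least $1/2$ we have, for all $U\subset V\subset J$
with $V\ne\varnothing$,
\begin{equation}\label{eq:good}
 T_V\ge cT_U,\qquad N_V\ge M^{kD|V|+\eps/2}(T_V/\tau)^{\varrho-1}.
\end{equation}
Fix $m$ and $m^k\alpha$ so that the conditional probability is still at
least $1/2$. Then $\alpha$ is uniformly distributed on a finite set
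$\Omega^*$, the part of $\Omega$ in one coset of $\Gamma_m$.

Call a label $i\in J\setminus U$ \emph{forced} at $U$ if
$T_{U\cup\{i\}}>|\cP_i|\,T_U/(2R)$. By the pigeonhole principle, and along
a subsequence of $M$, there is $\Omega'\subset\Omega^*$ with
$|\Omega'|\gtrsim|\Omega^*|$ on which three things are true. The
inequalities \eqref{eq:good} hold, the forced labels at each $U$ are
always the same, and $N_U=M^{\phi(U)+o(1)}$ for certain constants
$\phi(U)$.

Put $\Omega_U=m_U^k\Omega'$. For disjoint sets of labels we write $UB$
for $U\cup B$, and $\phi(B\mid U)=\phi(UB)-\phi(U)$. Each point of
$\Omega_U$ has $M^{\phi(U)+o(1)}$ preimages in $\Omega^*$. Therefore
$|\Omega_U|=|\Omega^*|M^{-\phi(U)+o(1)}$. For the same reason, every
fibre of the map $\Omega_U\to\Omega_{UB}$ has $\lesssim M^{\phi(B\mid U)}$
points, and the average fibre has $\gtrsim M^{\phi(B\mid U)}$. If
$U\subset V$ and $B\cap V=\varnothing$, a fibre of
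$\Omega_U\to\Omega_{UB}$ injects into a fibre of $\Omega_V\to\Omega_{VB}$,
by coprimality. With \eqref{eq:good} this gives, for nonempty $B$,
\begin{equation}\label{eq:super}
 kD|B|<\phi(B)\le\phi(B\mid U)\le\phi(B\mid V)\le k|B|.
\end{equation}

\paragraph{Two inequalities.}
Call $U$ \emph{free} if no label is forced at $U$. In that case
$\Theta^{(m)}_{J\setminus U}\ge T_U/2\gg1/Z$ on $\Omega_U$. Put
$b=\lceil2uz/k\rceil$ and $b'=\lceil2u'z/k\rceil$. Let $U$ be free and let
$B,B'$ be disjoint subsets of $J\setminus U$. We claim that
\begin{align}
 \phi(B\mid U)&\le2z&&\text{if }|B|=b',\label{eq:cap}\\
 \phi(B\mid UB')&\ge\phi(B\mid U)+2(\sigma-1)z
 &&\text{if }|B|=|B'|=b.\label{eq:growth}
\end{align}
The first is \eqref{eq:list}. For the second, take a fibre of
$\Omega_U\to\Omega_{UBB'}$. Let $\beta+\cF+\cF'$ be the smallest rectangle
containing it, with $\cF\subset\Gamma_{m_B}$ and
$\cF'\subset\Gamma_{m_{B'}}$. Then $\cF$ is in bijection with the
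corresponding fibre of $\Omega_{UB'}\to\Omega_{UBB'}$. Put
$\psi=\phi(B\mid UB')$. We have $|\cF|\lesssim M^\psi$, and we show that
\begin{equation}\label{eq:S}
 \cS(\cF)\lesssim1+M^\psi Z^{-2\sigma}.
\end{equation}

If $2u\le\cL(y,\sigma)$, this follows from \eqref{eq:parseval} and
\eqref{eq:pointwise}. Under \eqref{eq:rowgain} put $W=X^\eta$, and take a
maximal $Q\subset B$ with $m_Q^{k-1}m_B\le Y/W$. By the middle condition
in \eqref{eq:rowgain}, the empty set has this property and $B$ does not.
So $m_Q^{k-1}m_B\gg M^{1-k}Y/W$. With \eqref{eq:size} this gives
\[
 m_{B\setminus Q}^{k-1}\le X^{2u-y+\eta}=Y^{j+1}W^{-2a_{j-1}},\qquad
 k|Q|\ge(1+\delta)z(y-\eta-2u/k)-O(1).
\]
The cosets of $\Gamma_{m_Q}$ that meet $\cF$ correspond to a fibre of
$\Omega_{UB'Q}\to\Omega_{UBB'}$. By \eqref{eq:super} they number
$\lesssim M^{\psi-k|Q|/u}$. This is unchanged when $\cF$ is translated or
multiplied by a unit. Also $m_B/Y\le X^{2u/k-y}\le X^{-2\sigma}$. So
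Lemma~\ref{lem:gain} gives \eqref{eq:S} for large $z$.

The same argument applies to $\cF'$, with $\psi'=\phi(B'\mid UB)$. Apply
\eqref{eq:rect} to each rectangle and sum over $\Omega_{UBB'}$ by Cauchy's
inequality. The result is
\[
 |\Omega_U|^2Z^{-4}\lesssim
 |\Omega_{UB'}|\,(1+M^{\psi}Z^{-2\sigma})\cdot
 |\Omega_{UB}|\,(1+M^{\psi'}Z^{-2\sigma}).
\]
Let $a=\phi(B\mid U)$, $a'=\phi(B'\mid U)$ and $\iota=\psi-a=\psi'-a'$.
Comparing exponents, we get
\[
 (a-2z)+(a'-2z)\le\max(0,a+\iota-2\sigma z)+\max(0,a'+\iota-2\sigma z).
\]
By \eqref{eq:super} both $a$ and $a'$ exceed $2z$. If
$\iota<2(\sigma-1)z$, each term on the right would be smaller than the
matching term on the left. This proves \eqref{eq:growth}.

\paragraph{The contradiction.}
Call $i$ \emph{cheap} at $U$ if $\phi(\{i\}\mid U)\le k/u'$. By
\eqref{eq:super} we have $\sum_{i\in B}\phi(\{i\}\mid U)\le\phi(B\mid U)$.
So \eqref{eq:cap} provides a cheap label at every free $U$ with
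$|J\setminus U|\ge b'$.

Start from $U=\varnothing$. Adjoin a forced label whenever there is one,
and a cheap label otherwise. Stop when $\kappa b-b'$ labels have been
adjoined as cheap and $U$ is free. We must check that enough labels are
available. After $e_1$ cheap and $e_2$ forced steps, \eqref{eq:good} gives
$T_U/\tau\gtrsim M^{e_2}$, and hence
\[
 ke_1/u+(\varrho-1)e_2\le\phi(U)\le ke_1/u'+ke_2.
\]
The last condition in \eqref{eq:row} now gives $e_2\le e_1/u$. Thus
$|U|+b'\le\kappa b(1+1/u)\le|J|$ at every stage.

List the cheap labels in the order chosen, followed by any $b'$ unused
labels. Cut this list into consecutive blocks $B_1,\dots,B_\kappa$ of size
$b$. Let $U_i$ be the set reached just before the first label of $B_i$.
It is free, and $U_iB_i\subset U_{i+1}$. By \eqref{eq:super} and
$\kappa-1$ applications of \eqref{eq:growth},
\[
 \phi(B_\kappa\mid U_\kappa)>2z+2(\kappa-1)(\sigma-1)z.
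\]
On the other hand, \eqref{eq:super} and \eqref{eq:cap} give
\[
 \phi(B_\kappa\mid U_\kappa)\le(b-b')k/u'+2z\le bk/u'=2zu/u'+O(1).
\]
For large $z$ this contradicts \eqref{eq:row}. The proof of
Proposition~\ref{prop:step} is complete. \qed

\section{The linear coefficient}\label{sec:price}
Let $y_0$ be $9/2$ or $10$. Put $\Delta_0=1/(y_0-1)$ and
$v_0=1-\Delta_0-\log\Delta_0$, so that $v_0>1.96$. Take for $\varrho$ an
even integer nearest to $kv_0$. A \emph{menu} is a finite sequence of rows
$(y_i,D_i,\lambda_i)$, $1\le i\le l$, with $y_i$ nonincreasing and $D_i$
nondecreasing. It begins with a star row and ends with a Gram row having
$y_l=y_0$. Its \emph{price} is
\[
 C=2+\log(y_0-1)+\sum_{1\le i<l}(D_{i+1}-D_i)(y_i+\lambda_i/k-y_0).
\]
Write $F=F_{\{1,\dots,R\}}$.

\begin{proposition}\label{prop:moment}
If some menu has price $C$, and $r>kC+1/k$, then for all large $R$
\begin{equation}\label{eq:moment}
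 \int_\T|F(\alpha)|^r\dd\alpha\ll M^{-kR+O(1)}.
\end{equation}
\end{proposition}
\begin{proof}
Begin with all labels in $I$, and go through the rows in order. Skip row
$i$ if $R<\lceil(1+\delta)y_iz\rceil$. Otherwise move labels to $J$ until
$|I|=\lceil(1+\delta)y_iz\rceil$, and then remove labels by
Proposition~\ref{prop:step} for as long as it applies. Let $R_i$ labels
remain after row $i$. Then $R_i\le(1+\delta)(y_i+\lambda_i/k)z+1$, and at
the end $J$ is empty. Either nothing was removed or
$R_l\ge(1+\delta)y_0z$. Since $D_1=0$, the costs $kD|U|$ add up to
\[
 k\sum_{i<l}(D_{i+1}-D_i)(R_i-R_l)
 \le(1+\delta)kz\bigl(C-2-\log(y_0-1)\bigr)+O(1).
\]
For the final set $I$, \eqref{eq:wooley} gives
$E(I,\varnothing)\le z(\varrho+k\Delta y_0+O(\delta))+O(1)$.

Regard $\Delta$ as a function of $v=\varrho/k$. Then
$\Delta'=-\Delta/(1+\Delta)$ and $0<\Delta''\le4/27$. So $v+y_0\Delta$ is
stationary at $v_0$, where it equals $2+\log(y_0-1)$. As $|v-v_0|\le1/k$,
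it exceeds this value by less than $1/k^2$.

If $\delta$ is small, it follows that $E(\{1,\dots,R\},\varnothing)\le rz$
whenever $z,R\ge z_0$, for some integer $z_0$ independent of $R$. Hence
$\meas\{|F|\ge M^{-z}\}\lesssim M^{-kR+rz}$. Summing over the integers $z$
with $z_0\le z\le R$ bounds the integral by $M^{-kR+rz_0+o(1)}$.
\end{proof}

We shall take the rows along a continuous path from $(y_0,u_0)$ to
$(y_1,u_1)$, on which $y$ and $u=1/D$ are both nondecreasing. To these we
add a star row at some $y_*\ge y_1$ and a Gram row $(y_0,1/u_0',0)$ with
$u_0'\le u_0$. Suppose that the path consists of rectangle rows with a
common $\kappa$. As it is subdivided more finely, the price tends to a
limit which is at most
\begin{equation}\label{eq:price}
 2+\log(y_0-1)+\int_{y_0}^{y_1}\frac{\mathrm dy}u+\frac{y_*-y_1}{u_1}
 +\frac{2\kappa}k\Bigl(\log\frac{u_1}{u_0}+\frac{u_0+1}{u_0'}-1\Bigr).
\end{equation}
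For a path of Gram rows the last term is absent.

\begin{lemma}\label{lem:coeff}
For each $k\ge9$ there is an integer $r\ge4k+4$ with $r+1<5.5k$ for which
\eqref{eq:moment} holds. For $10\le k\le20$ one may take $r+1$ to be the
bound in Table~\ref{tab:small}.
\end{lemma}
\begin{proof}
Let $C$ be the value of \eqref{eq:price} and put $C^*=C+2/k+1/k^2$. Every
integer $r\ge\lfloor kC+1/k\rfloor+1$ is admissible, so it suffices to
show that $C^*<5.5$. Decimals in inequalities are rounded in the safe
direction.

\smallskip\noindent\emph{The range $9\le k\le50$.}
Take $y_0=10$ and Gram rows only. The lines $2u=(j+2)y-4a_j$, for
$j=1,2,3$, form the polygon through $(10,9)$, $(16,18)$, $(32,50)$ and
$(64,130)$. Follow it up to $u_1=2k$, and take $y_*=y_1$. For $k\le25$
this gives
\[
 C=2+\log9+\tfrac23\log2+\tfrac12\log(k/9)
 =4.65932\ldots+\tfrac12\log(k/9).
\]
So $C^*<5.5$, and the values of $\lfloor kC+1/k\rfloor+2$ are those of
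Table~\ref{tab:small}. For $25\le k\le50$ we get
$C<5.1702+\frac25\log(k/25)$. The resulting bound for $C^*$ increases with
$k$ and is below $5.488$ at $k=50$.

\smallskip\noindent\emph{Rectangle rows for $k\ge51$.}
Take $y_0=9/2$ and $u_0'=5/2$. Put $(\kappa,\eta)=(3,1.93)$ for
$k\le1000$, and $(\kappa,\eta)=(9,1.7)$ for $k>1000$. Consider the polygon
\[
 2u=\max_{1\le j\le4}\bigl((j+2)y-a_j\eta\bigr).
\]
It starts at $u_0=\frac32(y_0-\eta)$. Its vertices are at
$y=4\eta,\ 8\eta,\ 16\eta$, where $2u=9\eta,\ 25\eta,\ 65\eta$. On segment
$j$ define $\sigma$ by \eqref{eq:rowgain} and put $2u'=(j+1)y-4a_{j-1}$.
Throughout, $1/3<(y-\eta)/u\le2/3$.

On each segment $\sigma$ is a linear function of $1/u$, and $u/u'$ is a
convex one. So \eqref{eq:row} need only be tested at the ends. At a vertex
the segment on the right gives the larger value of $u/u'$, because
$\eta<2$. The values are as follows. The last column refers to
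$y\to\infty$ for $k\le1000$ and to $y=64$ for $k>1000$.
\begin{center}\small
\begin{tabular}{llccccc}
\toprule
&&$y=9/2$&$4\eta$&$8\eta$&$16\eta$&end\\
\midrule
$k\le1000$&$u/u'\le$&1.542&1.5565&1.430&1.329&1.200\\
&$1+(\kappa-1)(\sigma-1)\ge$&1.557&1.557&1.450&1.352&1.224\\
\midrule
$k>1000$&$u/u'\le$&1.680&1.822&1.610&1.454&1.275\\
&$1+(\kappa-1)(\sigma-1)\ge$&2.458&2.458&2.032&1.638&1.296\\
\bottomrule
\end{tabular}
\end{center}
As $\varrho-1\ge1.96k-2>1.822k$, all these points are rectangle rows. If
the path ends on the fourth segment, the first three terms of
\eqref{eq:price} add up to $K+\frac13\log(2u_1/(65\eta))$, where
\[
 K=2+\log\tfrac72+\tfrac23\log\frac{3\eta}{4.5-\eta}
 +\tfrac12\log\tfrac{25}9+\tfrac25\log\tfrac{13}5.
\]
We have $K<4.6873$ for $\eta=1.93$ and $K<4.5456$ for $\eta=1.7$.

\smallskip\noindent\emph{The range $51\le k\le170$.}
Stop at $u_1=2k$ and take $y_*=(4k+124)/6$. Then $y_*-y_1=10.695$, and
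\[
 C^*<3.54+\tfrac13\log k+\frac{6\log k+9.1}k.
\]
The right side is convex in $\log k$. It is below $5.492$ at $k=51$ and
below $5.487$ at $k=170$.

\smallskip\noindent\emph{The range $k\ge171$.}
Follow the polygon up to $y=64$. From there on take $\sigma=1.21$ for
$k\le1000$ and $\sigma=1.07$ for $k>1000$. Put $T=\sqrt{y/\sigma}$ and
$T'=\sqrt{y/2}$. Increase $u$ at $y=64$ until the first curve below is
reached, and follow it up to $y_1=y_*=4k^{2/3}$:
\[
 2u=\frac{y(T-1.7)}{1+T/k},\qquad 2u'=\frac{y(T'-1.7)}{1+T'/k}.
\]
Here $\sqrt{32}\le T'\le T\le T_*$, where $T_*=2k^{1/3}/\sqrt\sigma$, and
$(T_*-1.7)(T_*+10)\le k$. So $2u\le\cL(y,\sigma)$ and $2u'\le\cL(y,2)$.
Also $1\le u/u'\le(T-1.7)/(T'-1.7)$, and this bound is largest at $y=64$.
There it is below $1.41$ and $1.53$ in the two cases, while
$1+(\kappa-1)(\sigma-1)$ equals $1.42$ and $1.56$. Thus \eqref{eq:row}
holds. At $y_*$ we have $u'\ge2k$, because
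$(\sqrt2-1)k^{1/3}\ge1.7+\sqrt2\,k^{-1/3}$. So $y_*$ gives a star row.

The polygon reaches $y=64$ at $u=162.085$ and $u=165.65$ in the two cases.
Up to that point the first three terms of \eqref{eq:price} contribute less
than $5.0038$ and $4.9116$. With $T_1=8/\sqrt\sigma$, the rest of the
integral is
\[
 \int_{T_1}^{T_*}\frac{4(1+T/k)}{T(T-1.7)}\dd T
 \le\frac4{1.7}\log\frac{T_1}{T_1-1.7}-\frac4{T_*}
 +\frac{\frac43\log k-4}k.
\]
The first term on the right is below $0.6265$ and $0.5841$. Since
$u_1\le4k/\sqrt\sigma$, the last term of \eqref{eq:price} is below
$(6\log k+5.31)/k$ and $(18\log k+18)/k$. Altogether
\begin{align*}
 C^*&<5.631-2.2k^{-1/3}+(7.4\log k+3.4)/k&&(171\le k\le1000),\\
 C^*&<5.496-2k^{-1/3}+(19.4\log k+17)/k&&(k>1000).
\end{align*}
The first bound is convex in $k^{-1/3}$ and is below $5.478$ at both ends.
The second is below $5.496$, since $2k^{2/3}>19.4\log k+17$ for
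$k\ge1000$.
\end{proof}

\section{Representation and exceptional sets}\label{sec:represent}
For $k=1,\dots,8$ it is known that $G(k)$ is at most
$1,4,7,16,17,24,31,39$ \cite{VW,W16}. Each of these is below $5.5k$. Now
let $k\ge9$, take $r$ from Lemma~\ref{lem:coeff}, and put $s=r+1$. For a
large integer $N$ let $M=N^{1/(k(R+1))}$ and $P=2^{R^2}M^{R+1}$. With
$\cD=\cD_{\{1,\dots,R\}}$ define
\[
 f_0(\alpha)=\sum_{x\le P}\e(\alpha x^k),\qquad
 f_1(\alpha)=\sum_{d\in\cD}\sum_{x\le M}\e(\alpha(dx)^k).
\]
By \eqref{eq:moment} we can fix $R$ so large that
$\int|f_1|^r\ll P^{r-k+2^{-k-1}}$.

Let $\mathfrak M$ be the union of the arcs $|q\alpha-a|\le P^{1-k}/(2k)$
with $q\le P$. Let $\mathcal K$ be the union of the arcs
$|\alpha-a/q|\le QP^{-k}$ with $q\le Q=M^{1/10}$. In both cases $(a,q)=1$.
Below, $\eps$ is a positive constant that may decrease from line to line.
Outside $\mathfrak M$, Weyl's inequality gives $f_0\ll P^{1-2^{-k}}$. For
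real $v>k+2$ we have
\[
 \int_{\mathfrak M}|f_0|^v\dd\alpha\ll P^{v-k},\qquad
 \int_{\mathfrak M\setminus\mathcal K}|f_0|^v\dd\alpha\ll P^{v-k-\eps};
\]
see \cite[Lemma 5.1]{V89} and \cite[\S7]{D1}.

Let $2t$ be the even member of $\{r+2,r+3\}$, and put $A=\int|f_1|^{2t}$.
Counting solutions shows that $A\le\int|f_0|^2|f_1|^{2t-2}$. Splitting
this integral at $\mathfrak M$ gives
$A\ll P^{2t-k}+P^{(2t-k)/t}A^{1-1/t}$. Hence $A\ll P^{2t-k}$. On
$\mathfrak M\setminus\mathcal K$ we now apply H\"older's inequality with
this bound, taking $v=2t/(2t-r)>k+2$ and $v=2t$ in turn. Together with
Weyl's inequality this gives
\begin{equation}\label{eq:minor}
 \int_{\T\setminus\mathcal K}|f_0|\,|f_1|^r\dd\alpha\ll P^{s-k-\eps},\qquad
 \int_{\T\setminus\mathcal K}|f_0|^2|f_1|^{2t-2}\dd\alpha\ll P^{2t-k-\eps}.
\end{equation}

On $\mathcal K$ each $d\in\cD$ is prime to $q$. Sorting $x$ into classes
modulo $q$, we find that
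\[
 f_1(a/q+\beta)=\frac1q\sum_{x=1}^q\e(ax^k/q)\sum_{d\in\cD}
 \frac1d\int_0^{dM}\e(\beta\xi^k)\dd\xi+O(PQ^2/M).
\]
The usual approximation holds for $f_0$, and $\mathcal K$ has measure
$O(Q^3P^{-k})$. Let $w>2k$ be an integer and let $N/2<n\le N$. The singular
series and the singular integral can be completed with a power saving.
Since every $dM$ exceeds $N^{1/k}$, we obtain
\[
 \int_{\mathcal K}f_0f_1^{w-1}\e(-n\alpha)\dd\alpha
 =\Bigl(\sum_{d\in\cD}\frac1d\Bigr)^{w-1}
 \frac{\Gamma(1+1/k)^w}{\Gamma(w/k)}\,\mathfrak S_w(n)\,n^{w/k-1}
 +O(P^{w-k-\eps}).
\]
Here $\mathfrak S_w(n)$ is the classical singular series. It is $\gg1$ if
$w\ge4k$, and also if $w\ge2k+3$ and $k$ is not a power of two
\cite[Chapter 4]{Vbook}. Moreover $\sum_{d\in\cD}1/d\gg(\log N)^{-R}$.

Take $w=s$ and $n=N$. By the first bound in \eqref{eq:minor}, every large
$N$ is a sum of $s$ positive $k$th powers. This proves
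Theorem~\ref{thm:main}.

If $k$ is not a power of two, take $w=t$, which is at least $2k+3$. By
Bessel's inequality and the second bound in \eqref{eq:minor}, all but
$O(N^{1-\eps})$ integers in $(N/2,N]$ are sums of $t$ positive $k$th
powers. Since $t\le(r+3)/2<2.75k+1$, summing over dyadic intervals proves
Theorem~\ref{thm:density}.

\end{document}
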